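\documentclass[11pt,reqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\dpi}{d_\pi}
\newcommand{\cupp}{\smallsmile}
\newcommand{\df}[1]{\textbf{\textit{#1}}}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{thmthree}{Theorem 3}
\theoremstyle{definition}
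\newtheorem{definition}[theorem]{Definition}
\newtheorem*{KThm}{Kontsevich's Quantization Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{\bf On deformation quantization in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In characteristic zero, Kontsevich's formality theorem and the Goldman-Millson theorem together quantize every polynomial Poisson bracket. We show that this conclusion fails in every positive characteristic. We first exhibit a Poisson bracket on $\Z[x_1,x_2,x_3]$ which can be quantized modulo $h^{n+2}$ over a commutative ring $R$ exactly when $n!$ is invertible in $R$. We then determine the first obstruction for smooth affine symplectic varieties in characteristic $p$. A quantization modulo $h^{p+1}$ always exists, and one modulo $h^{p+2}$ exists if and only if the Cartier image of the symplectic form, viewed as a bivector field, is again Poisson. Finally, we deduce that in characteristic zero there are Poisson brackets on affine $3$-space, and affine symplectic fourfolds, which are not quantized by any algebraic family of finitely presented algebras.
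\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
The commutator in a one-parameter family of associative algebras induces a Poisson bracket on any commutative member of the family. Deformation quantization is the problem of going back from the bracket to the family. Its solution in characteristic zero is one of the best known applications of Maurer-Cartan theory. This paper concerns the same problem over other ground rings. We begin with the characteristic zero picture, which also fixes our terminology.

\paragraph{Quantization in characteristic zero}
Let $R$ be a commutative ring, and let $A$ be a commutative $R$-algebra with a \emph{Poisson bracket}, i.e.\ an alternating biderivation $\{\cdot,\cdot\}$ satisfying the Jacobi identity. A \emph{quantization} is an associative product on $A[[h]]$ of the form
\[
a*b=ab+h\mu_1(a,b)+h^2\mu_2(a,b)+\cdots,\qquad \mu_1(a,b)-\mu_1(b,a)=\{a,b\},
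\]
where the $\mu_j\colon A\times A\to A$ are $R$-bilinear. A \emph{quantization modulo $h^M$} is a product of the same kind on $A[h]/(h^M)$. The $\mu_j$ are not required to be differential operators.

\begin{KThm}[\cite{K1}; see \cite{Do} for rational coefficients]
If $R$ is a $\Q$-algebra, then every Poisson bracket on $R[x_1,\dots,x_d]$ has a quantization.
\end{KThm}

The proof has two halves. The formality theorem provides an $L_\infty$-quasi-isomorphism from polyvector fields to Hochschild cochains. The $L_\infty$ version of the theorem of W.\ Goldman and J.\ Millson \cite{GM,DR} then identifies equivalence classes of Maurer-Cartan elements on the two sides. Symplectic manifolds had been quantized earlier by M.\ De Wilde and P.\ Lecomte \cite{DWL} and by B.\ Fedosov \cite{Fe}. For smooth affine varieties, see A.\ Yekutieli \cite{Ye}.

\paragraph{Quantization in positive characteristic}
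A.\ Milham and C.\ L.\ Rogers \cite{MR} proved a Goldman-Millson theorem for complete $A_\infty$-algebras over any field, with a view toward noncommutative formality problems in positive characteristic. Taking that program as our starting point, we ask whether the quantization theorem survives there.

The denominators in the known formulas do not decide the question. For a constant bracket, a linear bracket, or a bracket $\{x_i,x_j\}=c_{ij}x_ix_j$, the standard star products involve division by every prime. Nevertheless these brackets are quantized over any ring by Weyl algebras, enveloping algebras, and quantum affine spaces. Every bracket on $R[x_1,x_2]$ has a quantization too, because the third Hochschild cohomology vanishes. The closest earlier results known to us are the following.
\begin{itemize}
\item R.\ Bezrukavnikov and D.\ Kaledin \cite{BK} construct and classify ``Frobenius-constant'' quantizations of symplectic varieties in odd characteristic; see also \cite{BKMV}. On an affine variety their theory applies precisely when the symplectic form is exact.
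\item O.\ Mathieu \cite{Ma} found Poisson algebras in characteristic zero that have no quantization. These algebras are singular.
\item B.\ Antieau, B.\ Bhatt, and A.\ Mathew \cite{ABM} showed that the Hochschild-Kostant-Rosenberg decomposition can fail for smooth projective varieties in characteristic $p$. That phenomenon is global, and does not occur for affine varieties.
\end{itemize}
We know of no earlier example of a Poisson bracket on a smooth affine variety that has no quantization.

\subsection*{Main results}
Our first theorem shows that the hypothesis on $R$ in Kontsevich's theorem is necessary. A single bracket, in the smallest possible number of variables, detects every prime. Put $f(t)=t^2-t^3$, and define
\begin{equation}\label{eq:bracket}
\{x_1,x_2\}=f(x_1)f(x_2),\qquad \{x_1,x_3\}=f(x_1)f(x_3),\qquad \{x_2,x_3\}=0 .
\end{equation}

\begin{thmone}[Thm.\ \ref{thm:main}]
Let $R$ be a commutative ring and $n\geq 1$. The Poisson bracket \eqref{eq:bracket} on $R[x_1,x_2,x_3]$ has a quantization modulo $h^{n+2}$ if and only if $n!$ is invertible in $R$. It has a quantization if and only if $R$ is a $\Q$-algebra.
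\end{thmone}

For symplectic structures we identify the first obstruction in general. A symplectic form $\om$ gives an isomorphism $\sharp$ from differential forms to polyvector fields, and $\sharp\om$ is the Poisson bivector. In characteristic $p$ the Cartier operator produces a second $2$-form $C\om$, and hence a second bivector field $\sharp(C\om)$.

\begin{thmtwo}[Thm.\ \ref{thm:exist}; Thm.\ \ref{thm:cartier}]
Let $(X,\om)$ be a smooth affine symplectic variety over a perfect field of characteristic $p>0$. Then $(X,\om)$ has a quantization modulo $h^{p+1}$. It has a quantization modulo $h^{p+2}$ if and only if $\sharp(C\om)$ satisfies the Jacobi identity.
\end{thmtwo}

The exact forms treated in \cite{BK} are those with $C\om=0$. In every even dimension at least $4$, a general symplectic form violates the criterion (Cor.\ \ref{cor:generic}). So the theorem of De Wilde-Lecomte and Fedosov also fails in characteristic $p$, even locally.

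Our last result is in characteristic zero. Many familiar quantizations are \emph{algebraic}: they are completions of flat families of finitely presented algebras over a curve (Def.\ \ref{def:alg}). The passage from formal to algebraic quantizations was studied by Kontsevich \cite{K2}, whose ``semi-formal'' deformations have polynomial growth. Reduction modulo $p$ gives an obstruction that needs no assumption on growth.

\begin{thmthree}[Thm.\ \ref{thm:char0}]
Over a field of characteristic zero, the bracket \eqref{eq:bracket} has no algebraic quantization. Neither does the affine symplectic fourfold of Example \ref{ex:four}.
\end{thmthree}

The proofs do not use a Goldman-Millson theorem. They compute the $p$th differential in the spectral sequence of the $h$-adic filtration on the Hochschild complex of a partial quantization. Taking $p$th powers of functions and of vector fields determines enough of this differential. On the other hand, the derivative of the product with respect to $h$ is a cocycle with leading term the Poisson bivector. Differentiating a deformation in its parameter is an old idea, which appears in \cite{DWL} and in Kaledin's work on formality \cite{Kal}. The use of $p$th powers and the Cartier operator in quantization comes from \cite{BK}. The limits of our results are stated in Rmk.\ \ref{rmk:limits}.

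\section{Preliminaries}\label{sec:prelim}
Throughout, $k$ is a perfect field of characteristic $p>0$; the prime $2$ is allowed. Unless stated otherwise, $A$ is either a smooth $k$-algebra which is a domain, or the fraction field of one. We write $K$ for the fraction field of $A$, and put
\[
\Om^j=\Lambda^j_A\,\Om^1_{A/k},\qquad T^j=\Lambda^j_A\Der_k(A).
\]
A bivector is identified with an alternating biderivation by $(D\wedge E)(a,b)=D(a)E(b)-E(a)D(b)$. We write $L_D$ for the Lie derivative, and $i_D$, $i_\alpha$ for contraction on the left with a vector field or a $1$-form. Derivations of graded algebras obey the Koszul sign rule.

\subsection{Hochschild cochains}\label{sec:hoch}
Let $\cC^j=\Hom_k(A^{\otimes j},A)$, with Hochschild differential $\delta_0$. The Hochschild-Kostant-Rosenberg theorem \cite{HKR} holds over $k$. It says that the cup product of derivations induces an isomorphism of graded algebras
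\[
T^\ast\cong HH^\ast(A,A),
\]
which we treat as an identification. The class of a cocycle $U$ is its antisymmetrization $\sum_\sigma \mathrm{sgn}(\sigma)U(a_{\sigma(1)},\dots,a_{\sigma(j)})$, with no division by $j!$. Indeed, this operation kills coboundaries and has the right value on cup products of derivations. In particular, symmetric $2$-cocycles are coboundaries.

We need two facts about the Gerstenhaber bracket \cite{G1}. First, for $o\in T^3$, the operator $[o,-]$ is a derivation of $T^\ast$ of degree $2$, and $[o,g]=i_{dg}o$ for $g\in A$. Second, for $U\in\cC^1$ and $V\in \cC^2$,
\begin{equation}\label{eq:action}
[U,V](a,b)=U(V(a,b))-V(Ua,b)-V(a,Ub).
\end{equation}
When $U=D$ is a derivation, this induces $L_D$ on $T^2$.

Now let $\mu=\sum h^j\mu_j\in\cC^2[[h]]$ be a product $*$, not necessarily associative, such that $\mu_0$ is the multiplication of $A$. Define $\delta$ and $\cupp$ on $\cC^\ast[[h]]$ by the usual formulas:
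\begin{align*}
(\delta U)(a_0,\dots,a_j)&=a_0*U(a_1,\dots,a_j)+\sum_{s=1}^{j}(-1)^sU(\dots,a_{s-1}*a_s,\dots)\\
&\qquad+(-1)^{j+1}U(a_0,\dots,a_{j-1})*a_j,\\
(U\cupp V)(a_1,\dots,a_{j+l})&=U(a_1,\dots,a_j)*V(a_{j+1},\dots,a_{j+l}).
\end{align*}
Let $\As(\mu)(a,b,c)=a*(b*c)-(a*b)*c$, and let a prime denote $d/dh$. The following standard identities hold with integer coefficients for any product:
\begin{equation}\label{eq:ids}
\delta^2=[\As(\mu),-],\qquad \delta\As(\mu)=0,\qquad \delta(\mu')=\As(\mu)',
\end{equation}
\begin{equation}\label{eq:vary}
\As(\mu+h^nV)\equiv\As(\mu)+h^n\delta V \pmod{h^{2n}}.
\end{equation}
Moreover, the antisymmetrization of $\As(\mu)$ is, up to sign, the Jacobiator of the commutator of $*$.

\subsection{The Cartier operator}\label{sec:cartier}
The Cartier operator is the isomorphism of graded rings $C\colon H^\ast(\Om^\ast,d)\to\Om^\ast$ determined by
\[
C(g^p)=g,\qquad C(g^{p-1}dg)=dg;
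\]
see \cite[Thm.\ 7.2]{Katz}. Hence the classes of the elements $g^p$ and $g^{p-1}dg$ generate the de Rham cohomology ring, and $C(dg/g)=dg/g$ for a unit $g$. Cartier's formula \cite{Ca} states that
\begin{equation}\label{eq:cartier1}
\bigl((C\alpha)(D)\bigr)^p=\alpha(D^p)-D^{p-1}(\alpha(D))
\end{equation}
for every closed $1$-form $\alpha$ and every $D\in T^1$. The extension to all degrees appears in \cite{BK}. We include a proof, valid also for $p=2$, in Appendix \ref{sec:apndx}.

\begin{lemma}\label{lem:contract}
If $\alpha\in\Om^j$ is closed and $D\in T^1$, then $i_{D^p}\alpha-L_D^{p-1}i_D\alpha$ is closed, and
\[
C\bigl(i_{D^p}\alpha-L_D^{p-1}i_D\alpha\bigr)=i_D\,C\alpha .
\]
\end{lemma}

\subsection{Passing to the fraction field}
The next two lemmas are standard. For the first, compare \cite{Kap}.

\begin{lemma}\label{lem:localize}
If a Poisson bracket on $A$ has a quantization modulo $h^M$, then so does its extension to $K$.
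\end{lemma}
\begin{proof}
Let $\cA$ be the quantization, which is unital because $A$ is. Let $S\subset\cA$ be the set of elements which are nonzero modulo $h$. These are not zero divisors. For $s\in S$ we have $(\mathrm{ad}\,s)^M=0$, so $s^M\cA\subseteq\cA s$ and $\cA s^M\subseteq s\cA$. Thus $S$ is an Ore set. The ring $S^{-1}\cA$ is flat over $\cA$, hence flat, and therefore free, over $k[h]/(h^M)$. Its reduction modulo $h$ is $K$, and its commutator induces a biderivation of $K$ extending the given bracket.
\end{proof}

\begin{lemma}\label{lem:leaves}
Let $E\subseteq\Der_k(K)$ be a $K$-subspace, and let $\gamma$ be a $2$-form whose restriction to $E$ has a symplectic basis $Y_1,\bar Y_1,\dots,Y_m,\bar Y_m$, with $\gamma(Y_s,\bar Y_s)=1$. Then $\rho=\sum_s Y_s\wedge \bar Y_s$ is Poisson if and only if $E$ is closed under the Lie bracket and $d\gamma$ restricts to zero on $E$.
\end{lemma}
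\begin{proof}
The vector fields $W_g=\rho(-,g)$ span $E$, and $\gamma(W_g,Y)=Y(g)$ for $Y\in E$. If $\rho$ is Poisson, then $[W_a,W_b]=-W_{\rho(a,b)}$, so $E$ is closed under brackets. Whenever $E$ is closed under brackets, the usual formula for the exterior derivative gives
\[
d\gamma(W_a,W_b,W_c)=-\sum_{\mathrm{cyclic}}\rho(\rho(a,b),c). \qedhere
\]
\end{proof}

\section{Lifting polyvector fields}\label{sec:lifts}
Here we set up the part of the $h$-adic spectral sequence that we need. We work with cochains, because our products are associative only up to a finite order. Fix a Poisson bivector $\pi\in T^2$, and write $X_g=\{-,g\}$ for $g\in A$.

\begin{definition}
Let $n\geq2$. An \df{$n$-product} for $\pi$ is a product $\mu$ as in Sec.\ \ref{sec:hoch} such that $\As(\mu)=h^{n+1}O$ for some $O\in\cC^3[[h]]$, and such that the cocycle $\mu_1$ represents $\pi$. By \eqref{eq:ids}, the constant term $O_0$ is a cocycle. Its class $o\in T^3$ is the \df{obstruction} of $\mu$.
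\end{definition}

An $n$-product exists if and only if $\pi$ has a quantization modulo $h^{n+1}$. We fix one for the rest of this section. Then $\cC^\ast[[h]]/(h^{n+1})$ is a dg associative algebra under $\delta$ and $\cupp$.

\subsection{Lifts and their coboundaries}
Let $1\leq r\leq n$. An \df{$r$-lift} of $u\in T^j$ is a cochain $U\in\cC^j[[h]]$ such that $\delta U=h^rW$ for some $W$, and such that the cocycle $U_0$ represents $u$. By \eqref{eq:ids},
\begin{equation}\label{eq:deltaW}
\delta W=h^{n+1-r}[O,U].
\end{equation}
So $W_0$ is a cocycle, and we denote its class by $c_r(U)\in T^{j+1}$. Every polyvector field has a $1$-lift. An $r$-lift is also an $s$-lift for each $s<r$, with $c_s=0$.

\begin{lemma}\label{lem:basic}
Let $U$ and $V$ be $r$-lifts of $u$ and $v$.
\begin{enumerate}
\item $U\cupp V$ is an $r$-lift of $u\wedge v$, and $c_r(U\cupp V)=c_r(U)\wedge v+(-1)^{|u|}u\wedge c_r(V)$.
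\item The element $\dpi u:=c_1(U)$ depends only on $u$. The operator $\dpi$ is the derivation of $T^\ast$ with $\dpi g=X_g$ for $g\in A$, and $\dpi D=-L_D\pi$ for $D\in T^1$.
\item $\dpi c_r(U)=0$ if $r<n$, and $\dpi c_r(U)=[o,u]$ if $r=n$. Moreover, $\dpi^2=0$ and $\dpi o=0$.
\item For every $w\in T^\ast$, the element $\dpi w$ has an $n$-lift with $c_n=[o,w]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is the Leibniz rule modulo $h^{n+1}$.

(2) A $1$-lift of $0$ has the form $\delta P+hQ$. Its coboundary is $h\delta_0Q_0$ modulo $h^2$, so $c_1$ vanishes on it. The formulas follow from $(\delta g)(a)=a*g-g*a$ and $\delta D=-[D,\mu]$.

(3) The cochain $W$ is a $1$-lift of $c_r(U)$, so the first assertion is \eqref{eq:deltaW}. Taking $r=1<n$ gives $\dpi^2=0$. Finally, $O$ is a $1$-lift of $o$ with $\delta O=0$.

(4) If $P$ is a cocycle representing $w$, then $h^{-1}\delta P$ has coboundary $h^n[O,P]$.
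\end{proof}

Thus $\dpi$ is the Lichnerowicz differential. Let $Z$ be its kernel, $B$ its image, and $H=Z/B$ the Poisson cohomology algebra. By Lemma \ref{lem:basic}, the elements of $Z$ which have an $r$-lift form a graded subring containing $B$.

\begin{lemma}\label{lem:adjust}
\leavevmode
\begin{enumerate}
\item If $r<n$ and $u\in Z$ has an $r$-lift with $c_r\in B$, then $u$ has an $(r+1)$-lift.
\item Suppose that every element of $Z$ has an $n$-lift. If $U$ is an $n$-lift of $u$, then $c_n(U)$ modulo $B$ depends only on $u$.
\item If $o\in B$, then $\pi$ has an $(n+1)$-product.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $U$ be the lift. If $r=1$, then $c_r(U)=0$. If $r\geq2$ and $c_r(U)=\dpi v$, subtract $h^{r-1}V$ from $U$, where $V$ is a cocycle representing $v$. In either case we may assume that $W_0=\delta_0P$. Then $U-h^rP$ is an $(r+1)$-lift.

(2) Let $U$ be an $r$-lift of $0$, with $2\leq r\leq n$, and write $U=\delta P+hQ$. Since $\delta^2P\equiv0$ modulo $h^{n+1}$, the cochain $Q$ is an $(r-1)$-lift, and $c_r(U)=c_{r-1}(Q)$. So it suffices to show that $c_r(Q)\in B$ for every $r$-lift $Q$ with $r<n$. This is clear for $r=1$. If $r\geq2$, then $Q$ lifts an element of $Z$. Subtracting an $n$-lift of that element does not change $c_r(Q)$, and leaves an $r$-lift of $0$. We conclude by the first observation and induction on $r$.

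(3) Let $o=\dpi v$, and let $V$ be a cocycle representing $v$. Since $2n\geq n+2$, Eq.\ \ref{eq:vary} shows that $\mu-h^nV$ is an $n$-product with obstruction $0$. So the $h^{n+1}$ coefficient of its associator is a coboundary $\delta_0P$. Subtracting $h^{n+1}P$ gives an $(n+1)$-product.
\end{proof}

\subsection{Three sources of lifts}
\begin{proposition}\label{prop:sources}
\leavevmode
\begin{enumerate}
\item The derivative $\mu'$ is an $n$-lift of $\pi$, and $c_n(\mu')=(n+1)o$.
\item Let $n\leq p$ and $g\in A$. Then $g^p$ has an $n$-lift, with $c_n=0$ if $n<p$, and with $c_n=X_g^p$ if $n=p$.
\item If $U$ is an $r$-lift of $D\in T^1$, then the $p$-fold composite $U^p$ is an $r$-lift of $D^p$, and $c_r(U^p)=L_D^{p-1}c_r(U)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By \eqref{eq:ids}, $\delta(\mu')=(n+1)h^nO+h^{n+1}O'$.

(2) We work modulo $h^{n+1}$, where $*$ is associative. Let $\ell$ and $\varrho$ be left and right $*$-multiplication by $g$. They commute, and $\varrho-\ell\equiv hX_g$ modulo $h^2$. Hence
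\[
\delta(g^{*p})=\varrho^p-\ell^p=(\varrho-\ell)^p=h^pX_g^p .
\]

(3) By \eqref{eq:action}, the operator $[U,-]$ on $\cC^2[[h]]$ is a sum of three commuting operators. Therefore $[U^p,-]=[U,-]^p$. Since $\delta U=-[U,\mu]$, we obtain $\delta(U^p)=[U,-]^{p-1}(\delta U)$. Now divide by $h^r$ and set $h=0$.
\end{proof}

\section{A bracket that can be quantized only in characteristic zero}\label{sec:main}
Let $f(t)=t^2-t^3$ and $f_i=f(x_i)$. Consider the commuting vector fields
\[
\xi_i=f_i\,\frac{\partial}{\partial x_i}\quad(i=1,2,3),\qquad \eta=\xi_2+\xi_3
\]
on $\Z[x_1,x_2,x_3]$. The bracket \eqref{eq:bracket} is the bivector $\pi=\xi_1\wedge\eta$. It is Poisson because $[\xi_1,\eta]=0$.

\begin{theorem}\label{thm:main}
Let $R$ be a commutative ring and $n\geq1$. The bracket $\pi$ on $R[x_1,x_2,x_3]$ has a quantization modulo $h^{n+2}$ if and only if $n!$ is invertible in $R$. It has a quantization if and only if $R$ is a $\Q$-algebra.
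\end{theorem}

The main step is the case of a field of characteristic $p$. Until the end of Sec.\ \ref{sec:obstruct} we take $A=K=k(x_1,x_2,x_3)$, and we put $a_i=x_i^p$.

\subsection{The Poisson cohomology}
\begin{lemma}\label{lem:pcurv}
In characteristic $p$ we have $\xi_i^p=a_i\xi_i$.
\end{lemma}
\begin{proof}
This is a statement in one variable $x$. The $1$-form dual to $\xi=f(x)\partial_x$ is
\begin{equation}\label{eq:alpha}
\alpha=\frac{dx}{x^2(1-x)}=d\Bigl(-\frac1x\Bigr)+d\log\frac{x}{1-x},\qquad\text{so}\qquad C\alpha=\frac{dx}{x(1-x)}=x\alpha .
\end{equation}
Since $\alpha(\xi)=1$, Eq.\ \ref{eq:cartier1} gives $\alpha(\xi^p)=x^p$.
\end{proof}

Let $\Lambda$ be the exterior algebra over $k$ on $\xi_1,\xi_2,\xi_3$, so that $T^\ast=K\otimes\Lambda$.

\begin{lemma}\label{lem:H}
The inclusion of $K^p\otimes\Lambda$ in $T^\ast$ induces an isomorphism $K^p\otimes\Lambda\cong H$. Moreover, $L_{\xi_i}(Z)\subseteq B$ for each $i$.
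\end{lemma}
\begin{proof}
We have $\dpi\xi_i=0$. So for $g\in K$ and $e\in\Lambda$,
\[
\dpi(ge)=X_g\wedge e=\bigl(\eta(g)\xi_1-\xi_1(g)\eta\bigr)\wedge e .
\]
The $\xi_i$ are commuting $K^p$-linear operators on $K$, with joint kernel $K^p$. By Lemma \ref{lem:pcurv}, $\xi_i$ satisfies the separable polynomial $t^p-a_it$. Extend scalars from $K^p$ to an algebraic closure. Then $K$ splits into joint eigenspaces, and the complex splits accordingly. On the summand with eigenvalues $(\lambda_1,\lambda_2,\lambda_3)$, the differential is exterior multiplication by $(\lambda_2+\lambda_3)\xi_1-\lambda_1\eta$. This summand is acyclic unless $\lambda_1=0$ and $\lambda_2=-\lambda_3$. If $\lambda_2=-\lambda_3\neq0$, then $a_2=\lambda_2^{p-1}=\lambda_3^{p-1}=a_3$, which is false. Hence only the joint kernel contributes, which proves the first assertion.

So $Z=B\oplus(K^p\otimes\Lambda)$. The operator $L_{\xi_i}$ commutes with $\dpi$ and kills $K^p\otimes\Lambda$, which proves the second.
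\end{proof}

\subsection{The obstruction}\label{sec:obstruct}
\begin{proposition}\label{prop:no}
The bracket $\pi$ on $K$ has no quantization modulo $h^{p+2}$.
\end{proposition}
\begin{proof}
Suppose that it has one. We regard it as a $p$-product with $o=0$, and apply Sec.\ \ref{sec:lifts} with $n=p$.

Let $r\leq p$, and let $U$ be an $r$-lift of $\xi_i$. Then $c_r(U)\in Z$ by Lemma \ref{lem:basic}(3). By Prop.\ \ref{prop:sources}(3) and Lemmas \ref{lem:pcurv} and \ref{lem:H},
\begin{equation}\label{eq:boot}
U^p\text{ is an $r$-lift of }a_i\xi_i,\quad\text{and}\quad c_r(U^p)=L_{\xi_i}^{p-1}c_r(U)\in B .
\end{equation}

We claim that every element of $Z$ has a $p$-lift. Suppose by induction that every element of $Z$ has an $r$-lift, where $1\leq r<p$. By \eqref{eq:boot} and Lemma \ref{lem:adjust}(1), each $a_i\xi_i$ has an $(r+1)$-lift. So does every element of $K^p$, by Prop.\ \ref{prop:sources}(2), and every element of $B$, by Lemma \ref{lem:basic}(4). These elements generate the ring $Z$, and the claim follows.

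Since $o=0$, Lemmas \ref{lem:basic} and \ref{lem:adjust}(2) now show that $c_p$ induces a derivation $\partial\colon H\to H$ of degree $1$. By Prop.\ \ref{prop:sources}, and by \eqref{eq:boot} with $r=p$,
\[
\partial\pi=0,\qquad \partial a_i=X_{x_i}^p,\qquad \partial(a_i\xi_i)=0 .
\]
We show that these equations are inconsistent. We have $X_{x_1}=-f_1\eta$, and $X_{x_i}=f_i\xi_1$ for $i=2,3$. In each case the coefficient is killed by the vector field that it multiplies. Therefore
\[
\partial a_1=-f_1^p(a_2\xi_2+a_3\xi_3),\qquad \partial a_i=f_i^p\,a_1\xi_1\quad(i=2,3).
\]
The Leibniz rule gives $\partial\xi_i=-a_i^{-1}\partial a_i\wedge\xi_i$ for all $i$. In particular $\xi_1\wedge\partial\eta=0$, and so
\[
\partial\pi=\partial\xi_1\wedge\eta
=\frac{f_1^p}{a_1}\,(a_2\xi_2+a_3\xi_3)\wedge\xi_1\wedge(\xi_2+\xi_3)
=\frac{f_1^p}{a_1}\,(a_3-a_2)\,\xi_1\wedge\xi_2\wedge\xi_3 .
\]
This is nonzero in $H$ by Lemma \ref{lem:H}, a contradiction.
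\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that $n!$ is not invertible in $R$. Then $R$ maps to an algebraically closed field $k$ of some characteristic $p$ with $0<p\leq n$. A quantization modulo $h^{n+2}$ over $R$ would give one modulo $h^{p+2}$ over $k$. This is impossible by Lemma \ref{lem:localize} and Prop.\ \ref{prop:no}. In particular, a quantization to all orders can exist only if $R$ is a $\Q$-algebra.

For the converse, Gerstenhaber's formula for two commuting derivations \cite{G2},
\[
a*b=\sum_{j\geq0}\frac{h^j}{j!}\,\xi_1^j(a)\,\eta^j(b),
\]
is a quantization over $\Q$. It remains to find a quantization modulo $h^{n+2}$ over $\Z[1/n!]$. If $n+1$ is composite, then $(n+1)!$ is a unit in this ring, and we simply truncate. If $n+1=p$ is prime, we truncate and replace the coefficient of $h^p$ by
\[
\mu_p(a,b)=\frac1{p!}\Bigl(\xi_1^p(a)\,\eta^p(b)-x_1^p\xi_1(a)\cdot\bigl(x_2^p\xi_2(b)+x_3^p\xi_3(b)\bigr)\Bigr).
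\]
We have changed the top coefficient by a biderivation, so the product is still associative modulo $h^{p+1}$. For integral $a$ and $b$, the expression in the large parentheses is divisible by $p$, by Lemma \ref{lem:pcurv}. So the product is defined over $\Z[1/n!]$. \qed

\section{The first obstruction for symplectic varieties}\label{sec:symp}
In this section $\om\in\Om^2$ is closed and nondegenerate. We normalize its Poisson bracket by $i_{X_g}\om=dg$. Let $\sharp\colon\Om^\ast\to T^\ast$ be the isomorphism of $A$-algebras with $\sharp(dg)=X_g$. Then
\[
\sharp\om=\pi,\qquad \sharp(i_D\om)=D,\qquad \sharp\circ d=\dpi\circ\sharp .
\]
So $H$ is the de Rham cohomology. By Sec.\ \ref{sec:cartier}, it is generated as a ring by the classes of the elements $g^p$ and $g^{p-1}X_g$.

\subsection{A corrected differential}
Fix an $n$-product with $2\leq n\leq p$. Let $o$ be its obstruction, and let $\theta=\sharp^{-1}o$, which is a closed $3$-form. The following lemma is a computation, which we defer to Appendix \ref{sec:apndx}.

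\begin{lemma}\label{lem:explicit}
For each $g\in A$, the vector field $g^{p-1}X_g$ has an $n$-lift. If $n<p$, it has one with $c_n=g^{p-1}[o,g]$.
\end{lemma}

Together with Prop.\ \ref{prop:sources}(2), this shows that every element of $Z$ has an $n$-lift. When $o\neq0$, however, $c_n$ need not take values in $Z$. To correct it, let $\iota$ be the $A$-linear derivation of $T^\ast$ of degree $1$ with $\iota(\sharp\alpha)=i_\alpha o$ for $\alpha\in\Om^1$. Since $\pi$ is alternating, $i_\alpha\circ\sharp=-\sharp\circ i_{\sharp\alpha}$. Therefore
\begin{equation}\label{eq:iota}
\iota D=-\sharp(i_D\theta)\qquad\text{for } D\in T^1 .
\end{equation}

\begin{proposition}\label{prop:partial}
For $u\in Z$ with an $n$-lift $U$, put $\partial u=c_n(U)-\iota u$. This induces a derivation $\partial\colon H\to H$ of degree $1$, and $\partial\pi=(n-2)o$ in $H$.
\end{proposition}
\begin{proof}
We first check that
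\begin{equation}\label{eq:homotopy}
\dpi\iota+\iota\dpi=[o,-].
\end{equation}
Both sides are derivations of degree $2$. On $g\in A$, both give $i_{dg}o$. On $X_g=\dpi g$, the left side gives $\dpi[o,g]$, and this equals $[o,\dpi g]$ by parts (3) and (4) of Lemma \ref{lem:basic}. These elements generate $T^\ast$, so \eqref{eq:homotopy} holds.

For $u\in Z$ we now have $\dpi c_n(U)=[o,u]=\dpi\iota u$, so $\partial u\in Z$. Its class is independent of $U$ by Lemma \ref{lem:adjust}(2). For $u=\dpi w$, the lift in Lemma \ref{lem:basic}(4) gives $\partial u=[o,w]-\iota\dpi w=\dpi\iota w\in B$. The Leibniz rule follows from Lemma \ref{lem:basic}(1).

To compute $\iota\pi$, choose a basis $e_s,\bar e_s$ of $1$-forms over $K$ with $\om=\sum e_s\wedge\bar e_s$, and let $P_s,\bar P_s$ be the dual basis. Then $P_s=\sharp\bar e_s$, $\bar P_s=-\sharp e_s$, and $\pi=\sum P_s\wedge\bar P_s$. Hence
\[
\iota\pi=\sum_s\bigl(\bar P_s\wedge i_{\bar e_s}o+P_s\wedge i_{e_s}o\bigr)=3o .
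\]
By Prop.\ \ref{prop:sources}(1), $\partial\pi=(n+1)o-3o$.
\end{proof}

\subsection{Existence through order $p$}
\begin{theorem}\label{thm:exist}
The Poisson bracket of $\om$ has a quantization modulo $h^{p+1}$.
\end{theorem}
\begin{proof}
Choose a cocycle $\mu_1$ representing $\pi$. The commutator of $\mu_0+h\mu_1$ is $h\{\cdot,\cdot\}$, which satisfies the Jacobi identity. So the $h^2$ coefficient of the associator is a cocycle with zero antisymmetrization, hence a coboundary. This gives a $2$-product $\mu_0+h\mu_1+h^2\mu_2$, and finishes the proof if $p=2$.

Let $p$ be odd, and take $\mu_1=\frac12\{\cdot,\cdot\}$. Passing to the opposite product and replacing $h$ by $-h$ fixes $\mu_1$ and transposes $\mu_2$. The condition on $\mu_2$ is affine-linear, so by averaging we may take $\mu_2$ symmetric. Then the commutator of $\mu_0+h\mu_1+h^2\mu_2$ is again $h\{\cdot,\cdot\}$. Its obstruction therefore vanishes, and we obtain a $3$-product.

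Finally, suppose that we have an $n$-product with $3\leq n<p$. By Prop.\ \ref{prop:sources}(2), $\partial(g^p)=0$. By Lemma \ref{lem:explicit},
\[
\partial(g^{p-1}X_g)=g^{p-1}[o,g]-g^{p-1}\iota X_g=0 .
\]
These classes generate $H$, so $\partial=0$. By Prop.\ \ref{prop:partial}, $(n-2)o\in B$. Since $0<n-2<p$, we have $o\in B$, and Lemma \ref{lem:adjust}(3) gives an $(n+1)$-product.
\end{proof}

\subsection{The obstruction at order $p+1$}
\begin{theorem}\label{thm:cartier}
The Poisson bracket of $\om$ has a quantization modulo $h^{p+2}$ if and only if the bivector field $\sharp(C\om)$ is Poisson.
\end{theorem}

Fix any $p$-product, and put
\[
\beta=C\om\in\Om^2,\qquad\kappa=C\theta\in\Om^3 .
\]
The ring isomorphism $C\circ\sharp^{-1}\colon H\to\Om^\ast$ carries $\partial$ to a derivation $\Delta$ of $\Om^\ast$ of degree $1$. Let $N$ be the endomorphism of the graded $A$-algebra $\Om^\ast$ with $N(i_D\om)=i_D\beta$ for $D\in T^1$. The theorem will follow from three identities.

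\begin{lemma}\label{lem:Delta}
For $g\in A$ and $\alpha\in\Om^1$,
\[
\Delta g=N(dg),\qquad \Delta(N\alpha)=N(d\alpha)+i_{\sharp\alpha}\kappa,\qquad \Delta\beta=-2\kappa .
\]
\end{lemma}
\begin{proof}
Let $D=X_g$. Since $L_Di_D\om=0$, Lemma \ref{lem:contract} gives $C(i_{D^p}\om)=i_D\beta$. In other words, the class of $D^p$ in $H$ corresponds to $N(dg)$. The first identity is therefore Prop.\ \ref{prop:sources}(2).

Let $U$ be a $p$-lift of $D$. Then $c_p(U)-\iota D\in Z$. The operator $L_D$ commutes with $\sharp$, so it maps $Z$ into $B$ by Cartan's formula. Using Prop.\ \ref{prop:sources}(3) and \eqref{eq:iota}, we find that in $H$
\[
\partial(D^p)=L_D^{p-1}\iota D-\iota(D^p)=\sharp\bigl(i_{D^p}\theta-L_D^{p-1}i_D\theta\bigr).
\]
By Lemma \ref{lem:contract}, this says that $\Delta(N\,dg)=i_{X_g}\kappa$. That is the second identity for $\alpha=dg$. The case $\alpha=a\,dg$ follows from the first identity and the Leibniz rule.

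The third identity is Prop.\ \ref{prop:partial} with $n=p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cartier}]
We will show that, for every $p$-product, $\kappa=0$ if and only if $\sharp\beta$ is Poisson. This suffices. Indeed, a $p$-product exists by Thm.\ \ref{thm:exist}, and if $\kappa=0$ then $o\in B$, so that Lemma \ref{lem:adjust}(3) applies. Conversely, a quantization modulo $h^{p+2}$ gives a $p$-product with $\kappa=0$.

Both conditions can be tested over $K$. The operators $\Delta$ and $N$ extend to forms over $K$, and Lemma \ref{lem:Delta} remains true there. Write $\beta=\sum_{s=1}^m e_s\wedge\bar e_s$, where the $1$-forms $e_s,\bar e_s$ are linearly independent. Complete them to a basis, and let $P_s,\bar P_s$ be the corresponding members of the dual basis. Then $i_{P_s}\beta=\bar e_s$ and $i_{\bar P_s}\beta=-e_s$. So the $2$-form
\[
\gamma=\sum_s i_{P_s}\om\wedge i_{\bar P_s}\om
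\]
satisfies $N\gamma=\beta$. Applying $\Delta$ to this equation, and using Lemma \ref{lem:Delta}, we get
\begin{equation}\label{eq:k1}
-2\kappa=N(d\gamma)-\sum_s\bigl(e_s\wedge i_{P_s}\kappa+\bar e_s\wedge i_{\bar P_s}\kappa\bigr).
\end{equation}
The same lemma gives
\begin{equation}\label{eq:k2}
i_{\sharp\alpha}\kappa=-N(d\alpha)\qquad\text{for every $1$-form $\alpha$ with }N\alpha=0 .
\end{equation}

We claim that $\kappa=0$ if and only if both of the following hold:
\begin{itemize}
\item[(a)] $N(d\alpha)=0$ for every $1$-form $\alpha$ with $N\alpha=0$;
\item[(b)] $N(d\gamma)=0$.
\end{itemize}
They are necessary by \eqref{eq:k1} and \eqref{eq:k2}. Conversely, suppose that they hold. The vector fields $\sharp\alpha$ in \eqref{eq:k2} are exactly those in the kernel of $\beta$. So (a) implies that $\kappa$ lies in the exterior algebra on the $e_s,\bar e_s$. The sum in \eqref{eq:k1} is then $3\kappa$. Hence $\kappa=N(d\gamma)$, which vanishes by (b).

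It remains to interpret (a) and (b). The transpose of $N$ on vector fields is $N^t(Y)=\sharp(i_Y\beta)$. Its image $E$ has basis $\sharp e_s=-N^t\bar P_s$, $\sharp\bar e_s=N^tP_s$. A form is killed by $N$ if and only if it restricts to zero on $E$. Therefore (a) says that $E$ is closed under the Lie bracket, and (b) says that $d\gamma$ restricts to zero on $E$. Since $\gamma(N^tY,N^tY')=\beta(Y,Y')$, the vectors $\sharp e_s,\sharp\bar e_s$ form a symplectic basis for $\gamma$ on $E$. By Lemma \ref{lem:leaves}, conditions (a) and (b) hold if and only if $\sharp\beta=\sum\sharp e_s\wedge\sharp\bar e_s$ is Poisson.
\end{proof}

\subsection{Examples}
\begin{example}\label{ex:affine}
Let $u=\sum_{i<j}u_{ij}(y)\,\partial_{y_i}\wedge\partial_{y_j}$ be any polynomial bivector field on $\Aff^m$. Then
\[
\om_u=\sum_i dx_i\wedge dy_i+\sum_{i<j}u_{ij}(y)^p\,(x_ix_j)^{p-1}\,dx_i\wedge dx_j
\]
is a symplectic form on all of $\Aff^{2m}$. We have $C\om_u=\sum_{i<j}u_{ij}\,dx_i\wedge dx_j$ and $\sharp(dx_i)=-\partial_{y_i}$, so that $\sharp(C\om_u)=u$. Thus $\om_u$ has a quantization modulo $h^{p+2}$ exactly when $u$ is Poisson. The choice $u=\partial_{y_1}\wedge(\partial_{y_2}+y_1\partial_{y_3})$ gives a symplectic form on $\Aff^6$ with no quantization.
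\end{example}

The obstruction can also be nonzero for a form which lifts to characteristic zero.

\begin{example}\label{ex:four}
Let $X\subset\Aff^4_\Z$ be the open set where $x(1-x)yw$ is invertible, in coordinates $x,y,z,w$. Let
\[
\om=\Bigl(\frac{dx}{x^2(1-x)}+\frac{dw}{w}\Bigr)\wedge\frac{dy}{y}+dz\wedge\frac{dw}{w}.
\]
Write this as $e_1\wedge e_2+e_3\wedge e_4$, in the order displayed, and put $\xi=f(x)\partial_x$. Then $\sharp e_1=-y\partial_y$, $\sharp e_2=\xi$, and $\sharp e_4=\partial_z$. In any characteristic $p$, Eq.\ \ref{eq:alpha} gives $C\om=(xe_1+(1-x)e_4)\wedge e_2$. Hence
\[
\sharp(C\om)=\xi\wedge\bigl(xy\,\partial_y+(x-1)\partial_z\bigr).
\]
The Lie bracket of the two factors is $f(x)(y\partial_y+\partial_z)$, which is not in their span. By Lemma \ref{lem:leaves}, $\sharp(C\om)$ is not Poisson. So for every prime $p$, the reduction of $(X,\om)$ has no quantization modulo $h^{p+2}$.
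\end{example}

\begin{corollary}\label{cor:generic}
Let $k$ be algebraically closed, $m\geq2$, and $l\geq3p-2$. Consider the vector space of closed $2$-forms on $\Aff^{2m}$ whose coefficients have degree at most $l$. All forms in a dense open subset are nondegenerate at the origin, and have no quantization modulo $h^{p+2}$ on any nonempty affine open set on which they are nondegenerate.
\end{corollary}
\begin{proof}
For a closed form $\om$, the coefficient of $x^b\,dx_i\wedge dx_j$ in $C\om$ is the $p$th root of the coefficient of $x^{pb}(x_ix_j)^{p-1}dx_i\wedge dx_j$ in $\om$. The value at the origin of the Jacobiator of $\sharp(C\om)$ depends only on the $1$-jets of $\om$ and $C\om$. It therefore depends only on the terms of $\om$ of degree at most $3p-2$. The $p$th powers of its components are regular functions of $\om$, on the open set of forms which are nondegenerate at the origin.

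These functions do not all vanish. To see this, take the product of Example \ref{ex:four} with the standard symplectic $\Aff^{2m-4}$, expand the form at a general point, and truncate in degree $l$. Now apply Thm.\ \ref{thm:cartier}.
\end{proof}

\begin{remark}\label{rmk:limits}
Theorem \ref{thm:cartier} settles the first obstruction only. We do not claim that the Jacobi identity for $\sharp(C\om)$ guarantees a quantization to all orders. We also have not proved that every degenerate Poisson bracket has a quantization modulo $h^{p+1}$, although the bracket \eqref{eq:bracket} does.
\end{remark}

\section{Consequences in characteristic zero}\label{sec:char0}
In this section $F$ is a field of characteristic zero.

\begin{definition}\label{def:alg}
An \df{algebraic quantization} of a Poisson $F$-algebra $A_F$ consists of:
\begin{itemize}
\item a smooth affine curve $\Spec S$ over $F$, and an element $h\in S$ with $S/hS=F$;
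\item a finitely presented associative $S$-algebra $\cA$ which is flat over $S$;
\item an isomorphism $\cA/h\cA\cong A_F$ under which $h^{-1}(ab-ba)$ induces the Poisson bracket.
\end{itemize}
\end{definition}

Weyl algebras, enveloping algebras, and quantum affine spaces are examples. The other fibers of $\cA$ are not required to be Noetherian, or to have polynomial growth.

\begin{theorem}\label{thm:char0}
Neither the bracket \eqref{eq:bracket} on $F[x_1,x_2,x_3]$, nor the symplectic variety $X_F$ of Example \ref{ex:four}, has an algebraic quantization.
\end{theorem}
\begin{proof}
In both cases $A_F=A_\Z\otimes F$, where $A_\Z$ is a finitely generated commutative ring with a Poisson bracket, which is free as an abelian group. Suppose that $\cA$ is an algebraic quantization, and fix a finite presentation of it.

The finitely many elements of $S$ which occur in the relations have expansions in $F[[h]]$. All of these lie in $R[[h]]$ for a single finitely generated subring $R\subset F$. This is Eisenstein's theorem. It holds because the curve, these functions, and the \'etale coordinate $h$ at the marked point all spread out over such a ring. For each $M\geq1$, let $\cA_M$ be the algebra over $R[h]/(h^M)$ with the same generators and relations as $\cA$. The finitely presented $R$-algebras $\cA_1$ and $A_R=A_\Z\otimes R$ become isomorphic over $F$. After enlarging $R$ once more, the given isomorphism descends to $\cA_1\cong A_R$.

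We claim that this one ring $R$ works for every $M$. For $j<M$, consider the maps
\[
A_R\cong\cA_1\xrightarrow{\ h^j\ }h^j\cA_M/h^{j+1}\cA_M\longrightarrow h^j\cA/h^{j+1}\cA\cong A_F ,
\]
where the last isomorphism comes from flatness. The first arrow is surjective, and the composite is the inclusion $A_R\subseteq A_F$. Hence the first arrow is bijective and the second is injective. It follows that any lift of an $R$-basis of $A_R$ is a basis of $\cA_M$ over $R[h]/(h^M)$, and that $\cA_M$ embeds in $\cA/h^M\cA$. So for every $M\geq2$, the algebra $\cA_M$ is a quantization of $A_R$ modulo $h^M$.

Now choose a maximal ideal of $R$. Its residue field is finite, of some characteristic $p$. Reducing $\cA_{p+2}$ gives a quantization modulo $h^{p+2}$ over that field. This contradicts Thm.\ \ref{thm:main} in the first case, and Example \ref{ex:four} in the second.
\end{proof}

\appendix
\section{Appendix: Proofs of Lemmas \ref{lem:contract} and \ref{lem:explicit}}\label{sec:apndx}

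\begin{proof}[Proof of Lemma \ref{lem:contract}]
Write $L=L_D$, $i=i_D$, and $J=i_{D^p}-L^{p-1}i$. Then $dJ+Jd=L_{D^p}-L^p=0$, so $J$ acts on de Rham cohomology. Let $\alpha$ and $\tilde\alpha$ be closed forms, with $\alpha$ of degree $j$. We have $\binom{p-1}{s}\equiv(-1)^s$ modulo $p$, and $L^{s+1}=dL^si$ on closed forms. Expanding $L^{p-1}i(\alpha\wedge\tilde\alpha)$ by the Leibniz rule therefore gives
\[
J(\alpha\wedge\tilde\alpha)-J\alpha\wedge\tilde\alpha-(-1)^j\alpha\wedge J\tilde\alpha
=(-1)^j\,d\sum_{s=0}^{p-2}(-1)^s\,L^si\alpha\wedge L^{p-2-s}i\tilde\alpha .
\]
So $CJC^{-1}$ is a derivation of $\Om^\ast$. It vanishes on $\Om^0$, and it agrees with $i_D$ on $\Om^1$ by \eqref{eq:cartier1}. Hence $CJ=i_DC$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:explicit}]
Let $\Theta=h^{-1}\delta g\in\cC^1[[h]]$. Then $\Theta_0=X_g$ and $\delta\Theta=h^n[O,g]$. We write $\Theta^j$ for the $j$-fold composite, and $g^{*m}$ for the $m$th power of $g$ under $*$, which is well defined modulo $h^{n+1}$. A factor $g^{*0}$ is to be omitted.

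Right multiplication by $g$ is left multiplication plus $h\Theta$, and these operators commute modulo $h^{n+1}$. Also, $\Theta$ is a derivation of $*$ modulo $h^n$. Therefore
\begin{align*}
\delta(g^{*m})&\equiv\sum_{i=1}^m\binom mi h^i\,g^{*(m-i)}\cupp\Theta^i \pmod{h^{n+1}},\\
\delta(\Theta^j)&\equiv-\sum_{i=1}^{j-1}\binom ji\Theta^i\cupp\Theta^{j-i} \pmod{h^{n}}.
\end{align*}
For $1\leq j\leq p-1$, let $\varepsilon_j$ be the integer $\frac1p\binom pj$, and define
\[
U=\sum_{j=1}^{p-1}\varepsilon_j\,h^{j-1}\,g^{*(p-j)}\cupp\Theta^j .
\]
Then $U_0=g^{p-1}X_g$. We compute $\delta U$ modulo $h^{n+1}$. For $j=1$ we use the exact formula for $\delta\Theta$. For $j\geq2$ the second congruence suffices, because of the factor $h^{j-1}$. If $i,j\geq1$ and $i+j<p$, then the coefficient of $h^{i+j-1}g^{*(p-i-j)}\cupp\Theta^i\cupp\Theta^j$ in $\delta U$ is
\[
\varepsilon_j\binom{p-j}{i}-\varepsilon_{i+j}\binom{i+j}{i}=0 .
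\]
What remains is
\[
\delta U\equiv h^n\,g^{*(p-1)}\cupp[O,g]+h^{p-1}\sum_{j=1}^{p-1}\varepsilon_j\,\Theta^{p-j}\cupp\Theta^j\pmod{h^{n+1}} .
\]
Since $\varepsilon_j=\varepsilon_{p-j}$, the constant term of the last sum is a symmetric $2$-cochain, and its antisymmetrization is zero.

If $n<p$, it follows that $U$ is an $n$-lift with $c_n(U)=g^{p-1}[o,g]$. If $n=p$, then $U$ is a $(p-1)$-lift with $c_{p-1}(U)=0$, and Lemma \ref{lem:adjust}(1) gives a $p$-lift.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABM} B.\ Antieau, B.\ Bhatt, and A.\ Mathew, Counterexamples to Hochschild-Kostant-Rosenberg in characteristic $p$, \emph{Forum Math.\ Sigma} 9 (2021).
\bibitem{BK} R.\ Bezrukavnikov and D.\ Kaledin, Fedosov quantization in positive characteristic, \emph{J.\ Amer.\ Math.\ Soc.} 21 (2008).
\bibitem{BKMV} E.\ Bogdanova, D.\ Kubrak, J.\ Mundinger, and V.\ Vologodsky, The canonical global quantization of symplectic varieties in characteristic $p$, arXiv preprint (2022).
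\bibitem{Ca} P.\ Cartier, Questions de rationalit\'e des diviseurs en g\'eom\'etrie alg\'ebrique, \emph{Bull.\ Soc.\ Math.\ France} 86 (1958).
\bibitem{DWL} M.\ De Wilde and P.\ Lecomte, Existence of star-products and of formal deformations of the Poisson Lie algebra of arbitrary symplectic manifolds, \emph{Lett.\ Math.\ Phys.} 7 (1983).
\bibitem{Do} V.\ Dolgushev, A formality quasi-isomorphism for Hochschild cochains over rationals can be constructed recursively, \emph{Int.\ Math.\ Res.\ Not.} (2018).
\bibitem{DR} V.\ Dolgushev and C.\ L.\ Rogers, A version of the Goldman-Millson theorem for filtered $L_\infty$-algebras, \emph{J.\ Algebra} 430 (2015).
\bibitem{Fe} B.\ Fedosov, A simple geometrical construction of deformation quantization, \emph{J.\ Differential Geom.} 40 (1994).
\bibitem{G1} M.\ Gerstenhaber, The cohomology structure of an associative ring, \emph{Ann.\ of Math.} 78 (1963).
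\bibitem{G2} M.\ Gerstenhaber, On the deformation of rings and algebras III, \emph{Ann.\ of Math.} 88 (1968).
\bibitem{GM} W.\ Goldman and J.\ Millson, The deformation theory of representations of fundamental groups of compact K\"ahler manifolds, \emph{Publ.\ Math.\ IH\'ES} 67 (1988).
\bibitem{HKR} G.\ Hochschild, B.\ Kostant, and A.\ Rosenberg, Differential forms on regular affine algebras, \emph{Trans.\ Amer.\ Math.\ Soc.} 102 (1962).
\bibitem{Kal} D.\ Kaledin, Some remarks on formality in families, \emph{Mosc.\ Math.\ J.} 7 (2007).
\bibitem{Kap} M.\ Kapranov, Noncommutative geometry based on commutator expansions, \emph{J.\ Reine Angew.\ Math.} 505 (1998).
\bibitem{Katz} N.\ Katz, Nilpotent connections and the monodromy theorem: applications of a result of Turrittin, \emph{Publ.\ Math.\ IH\'ES} 39 (1970).
\bibitem{K1} M.\ Kontsevich, Deformation quantization of Poisson manifolds, \emph{Lett.\ Math.\ Phys.} 66 (2003).
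\bibitem{K2} M.\ Kontsevich, Deformation quantization of algebraic varieties, \emph{Lett.\ Math.\ Phys.} 56 (2001).
\bibitem{Ma} O.\ Mathieu, Homologies associated with Poisson structures, in \emph{Deformation Theory and Symplectic Geometry (Ascona, 1996)}, Kluwer, 1997.
\bibitem{MR} A.\ Milham and C.\ L.\ Rogers, On the Goldman-Millson theorem for $A_\infty$-algebras in arbitrary characteristic, arXiv preprint (2022).
\bibitem{Ye} A.\ Yekutieli, Deformation quantization in algebraic geometry, \emph{Adv.\ Math.} 198 (2005).
\end{thebibliography}

\end{document}
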